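\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Op}{Op}

\title[Generic failure of QNM expansions]%
{Generic failure of quasi-normal mode expansions\\
near Kerr--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Linear waves on a slowly rotating Kerr--de Sitter black hole can be
expanded in quasi-normal modes. We prove that a generic small
stationary perturbation of the metric destroys this expansion, which
gives a negative answer to a question of Dyatlov. For a residual set of
smooth perturbations supported near the photon sphere, there is a smooth
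wave whose mode amplitudes are not polynomially bounded, so that its
series of modes diverges even in distributions. Moreover, the cutoff
resolvent exceeds all powers of the frequency throughout every
sufficiently deep strip, so that no choice of contour restores an
expansion to high order. The obstruction is a single trapped light ray
which crosses a Birkhoff zone of instability.
\end{abstract}

\maketitle

\addcontentsline{toc}{section}{Introduction}

A disturbed black hole is expected to ring down: a wave $u$ should have
the form
\begin{equation}\label{e:expansion}
u(t)=\sum_{\Imag\omega_j>-\nu}e^{-i\omega_jt}c_j+O(e^{-\nu t}),
\quad t\to+\infty,
\end{equation}
where the quasi-normal modes (QNMs) $\omega_j$ depend only on the black
hole. Once $\nu$ is large enough to include the modes produced by
trapped light rays, the sum is infinite, and its convergence is part of
the assertion.

Bony and H\"afner~\cite{b-h} proved~\eqref{e:expansion} for
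Schwarzschild--de Sitter, and Dyatlov~\cite[Theorem~2]{zeeman} proved it
for slowly rotating Kerr--de Sitter. Both proofs separate variables. At
the end of the introduction to~\cite{zeeman}, Dyatlov asks whether the
expansion survives a perturbation of the metric, and suggests that it
might follow from normal hyperbolicity of the trapped set, which is a
stable property.

Much of the theory has since been shown to be stable. For small
stationary perturbations, the QNMs are discrete and there is a strip
containing only finitely many of them, by the work of Wunsch--Zworski~\cite{w-z}
and Vasy~\cite{v}. Dyatlov~\cite{nhp,kdsu,gaps} obtained under pinching
conditions a first band of QNMs obeying a Weyl law, further gaps below
it, and a microlocal projector onto this band as a whole. These results
say nothing about individual modes in a band, or about the depths at
which bands overlap. We show that the expansion fails generically in
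both respects.

Let $g_0$ be the Kerr--de Sitter metric on $\mathbb R_t\times X$ with
mass $M_0$, cosmological constant $\Lambda$, and rotation parameter $a$.
Here $0<9\Lambda M_0^2<1$, and the slice $X$ extends a little beyond
both horizons. Fix thin shells $\Omega_0\Subset\Omega\Subset X$ around
the sphere $\{r=3M_0\}$ and a real function $\chi\in C_0^\infty(\Omega)$ equal to 1 near
$\overline\Omega_0$. Let $\mathcal G$ be the space of smooth Lorentzian
metrics which are independent of $t$ and equal to $g_0$ outside
$\mathbb R\times\Omega_0$, with the $C^\infty$ topology. For
$g\in\mathcal G$ near $g_0$, the QNMs are the poles of the scattering
resolvent $R(\omega)$; see Section~\ref{s:setup}. Put
$$
R_\chi(\omega)=\chi R(\omega)\chi,\quad
\|\cdot\|_N=\|\cdot\|_{H^N\to H^{-N}},\quad
\mu_0={\sqrt{1-9\Lambda M_0^2}\over 3\sqrt3M_0}.
$$
For $a=0$, the QNMs of the $m$-th overtone approach the line
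$\Imag\omega=-(m+1/2)\mu_0$.

\begin{theo}\label{t:resolvent}
There is $a_0>0$ such that for $0<|a|<a_0$ one can find a neighborhood
$\mathcal U$ of $g_0$ in $\mathcal G$ and a residual set
$\mathcal R\subset\mathcal U$ with the following property. For each
$g\in\mathcal R$ there are numbers
$0.9\mu_0\leq\mu_-<\mu_+\leq1.1\mu_0$ such that for all integers
$m,N\geq0$ and every compact set
\begin{equation}\label{e:J}
J\subset\big((m+1/2)\mu_-,(m+1/2)\mu_+\big),
\end{equation}
there is a constant $C$ for which
\begin{equation}\label{e:lower}
\|R_\chi(\omega)\|_N\geq|\omega|^N
\quad\text{if }-\Imag\omega\in J,\ |\Real\omega|\geq C,
\end{equation}
and $\omega$ is not a QNM. In particular, since the intervals
in~\eqref{e:J} cover a half-line $[\nu_*,\infty)$, the
bound~\eqref{e:lower} holds for every compact $J\subset[\nu_*,\infty)$.
\end{theo}

By contrast, the resolvent of $g_0$ is polynomially bounded in every
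strip, at polynomial distance from its poles~\cite[Proposition~1.2]{zeeman}.
Expansions are proved by moving a contour through the region where such
a bound holds. Theorem~\ref{t:resolvent} leaves no such contour below
depth $\nu_*$.

The next theorem shows that the expansion itself fails. For
$f\in C_0^\infty((0,1)\times\Omega)$, let $u$ solve
\begin{equation}\label{e:wave}
-|\det g|^{1/2}\Box_gu=f,\quad u=0\text{ for }t<0.
\end{equation}
For $t\geq1$ this is a free wave with smooth Cauchy data. With
$\hat f(\omega)=\int e^{i\omega t}f(t)\,dt$, the contribution of a QNM
$\omega_j$ to~\eqref{e:expansion} is
$$
u_j(t)=-i\Res_{\omega=\omega_j}e^{-i\omega t}R(\omega)\hat f(\omega).
$$

\begin{theo}\label{t:waves}
The set $\mathcal R$ can be chosen so that the following holds for all
$g\in\mathcal R$.

1. All nonzero poles of $R_\chi$ have order one, so that
$\chi u_j(t)=e^{-i\omega_jt}c_j$ for $\omega_j\neq0$. There exist
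$f\in C_0^\infty((0,1)\times\Omega)$ and $\phi\in C_0^\infty(\Omega)$
such that for every $N$,
$$
\sup\big\{|\omega_j|^{-N}|\langle c_j,\phi\rangle|\ :\
\Imag\omega_j>-\tfrac34\mu_0,\ |\omega_j|\geq1\big\}=\infty.
$$
Hence for every $\nu\geq\frac34\mu_0$ the series in~\eqref{e:expansion}
diverges in $\mathcal D'(\Omega)$, at every time and for every ordering
of its terms.

2. For every $\nu\geq\nu_*$ there exists
$f\in C_0^\infty((0,1)\times\Omega)$ such that no solution
$v\in C^\infty(\mathbb R\times\overline X)$ of $\Box_gv=0$ satisfies
estimates of the form
\begin{equation}\label{e:splitting}
\|u(t)-v(t)\|_{H^s(X)}\leq C_s\langle t\rangle^{N_s}e^{-\nu t},
\quad t\in\mathbb R,\ s\geq0.
\end{equation}
\end{theo}

Part~2 does not refer to any method of summation. For $t>0$,
\eqref{e:splitting} says that $v$ describes $u$ to order $\nu$. For
$t<0$, it says that $v$ obeys the bound satisfied by each mode with
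$\Imag\omega_j\geq-\nu$. Thus no regrouping of the modes which preserves
this bound can give an expansion.

The lower bounds previously known to us for trapping of this kind are
logarithmic on the real line (Bony--Burq--Ramond~\cite{b-b-r}) and
polynomial below it (Dyatlov--Waters~\cite{d-w}). They are compatible
with~\eqref{e:expansion}. Large resolvent norms away from the spectrum
are a familiar feature of nonselfadjoint operators, see~\cite{da,d-s-z}.
There they come from a bracket condition on a complex principal symbol,
whereas our principal symbol is real. In physics, the instability of
QNMs and the convergence of sums over overtones have been studied for
instance in~\cite{j-m-a} and~\cite{a-w,c-k-b}; the divergence found here
concerns instead $\Real\omega\to\infty$ at bounded depth. For recent
results on the QNMs of the exact metrics, see~\cite{hi,h-z,p-v,st}.

The mechanism is as follows. Let $\gamma$ be a trapped ray, and let
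$e^{L(t)}$ be the factor by which the flow along $\gamma$ expands the
unstable direction. A wave packet on $\gamma$ in the $m$-th transversal
state has amplitude $e^{-(m+1/2)L(t)}$. Suppose that $L(t)/t\to\mu_\pm$
as $t\to\pm\infty$, with $\mu_-<\mu_+$. For $\nu\in J$, the amplitude
multiplied by $e^{\nu t}$ decays in both time directions, and integrating
the packet in time gives a quasimode. If the flow along the trapped set
has zero Lyapunov exponents on $\gamma$, then the packet can be followed
for an arbitrary multiple of the time $\log|\omega|$, and the quasimode
is accurate to all orders. The idea of integrating a Gaussian beam over a
logarithmic time is taken from~\cite{d-w}.

The metric $g_0$ has no such ray, since its trapped set is foliated by
invariant tori. A generic perturbation breaks the resonant tori and
creates a Birkhoff zone of instability. By a theorem of
Mather~\cite{ma}, some ray passes from one boundary torus of the zone to
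the other. By a theorem of Arnaud and Berger~\cite{a-b}, the tangential
exponents of these tori vanish. We show that their transversal exponents
are generically different.

In Section~\ref{s:proofs} we derive both theorems from a dynamical lemma
and a quasimode lemma. These are proved in Sections~\ref{s:dynamics}
and~\ref{s:quasimodes}, using tools collected in
Section~\ref{s:prelim}. Appendix~\ref{s:simple} shows that the poles
generically have order one.

Several questions remain. The perturbed metrics are not required to solve
the vacuum Einstein equations. We have no useful upper bound for $\nu_*$,
which is determined by the small difference $\mu_+-\mu_-$. We do not
exclude summation methods whose sums violate~\eqref{e:splitting} for
negative times. Finally, we use the smallness of $a$ mainly to keep the
trapped set out of the ergoregion, to have a gap below the first band,
and to verify a twist condition. We expect Theorem~\ref{t:resolvent} to
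hold for all subextremal rotating black holes.

\section{Proofs of Theorems~\ref{t:resolvent} and~\ref{t:waves}}\label{s:proofs}

\subsection{Perturbations of the Kerr--de Sitter metric}\label{s:setup}

We use the signature $(-,+,+,+)$ and the Kerr-star coordinates
$(t,r,\theta,\varphi)$ of~\cite[Section~1.1]{zeeman}, chosen to agree
with the Boyer--Lindquist coordinates on $\Omega$. If $r_\pm$ are the
radii of the horizons, then $X=(r_--\delta,r_++\delta)\times\mathbb S^2$.
We regard $X$ as a shell in $\mathbb R^3_x$, with Lebesgue measure, and
write $H^s(X)$ for the space of restrictions of functions in
$H^s(\mathbb R^3)$. The metric is defined near the closure of a slightly
larger shell $X'$. For $a_0$ and $\mathcal U$ small, $dt$ is timelike
everywhere and $\partial_t$ is timelike on $\overline\Omega$.

Put $G^{ij}=|\det g|^{1/2}g^{ij}$, in the coordinates $(t,x)$. Since
$\det G=\det g$, the tensor $G$ determines $g$, and we use it as a
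coordinate on $\mathcal G$. The operator in~\eqref{e:wave} is
$-\partial_iG^{ij}\partial_j$. Replacing $\partial_t$ by $-i\omega$, we
get an operator $P(\omega)$ on $X$, which is symmetric for real $\omega$
and elliptic on $\overline\Omega$. For $\omega=h^{-1}+O(1)$, the
semiclassical principal symbol of $h^2P(\omega)$ is
$$
p(x,\xi)=G(x;-1,\xi),
$$
where $G(x;\tau,\xi)$ is the quadratic form of $G$. Changing the metric
in $\mathcal G$ amounts to adding to $p$ any small real polynomial of
degree at most two in $\xi$, with coefficients supported in
$\overline\Omega_0$.

The following facts are due to Vasy~\cite[Sections~2 and~6]{v};
see~\cite[Section~5.1]{h-v} for the formulation with a spacelike
boundary.

\begin{prop}\label{l:vasy}
Fix $\nu_0>0$ and $g\in\mathcal U$, and let $s$ be large. Put
$\mathcal X^s=\{u\in H^s(X):P(0)u\in H^{s-1}(X)\}$.

1. For $\Imag\omega>-\nu_0$, $P(\omega):\mathcal X^s\to H^{s-1}(X)$ is a
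holomorphic Fredholm family with a meromorphic inverse $R(\omega)$. There
is $C_e$ such that $R(\omega)$ has no poles in $\Imag\omega\geq C_e$ and
is polynomially bounded on horizontal lines there.

2. Let $Q$ be a compactly microlocalized semiclassical pseudodifferential
operator with kernel supported in $\{\chi=1\}^2$, whose principal symbol
is nonnegative, and positive on the part of $\{p=0\}$ over
$\overline\Omega_0$. If $\omega-h^{-1}$ lies in a fixed compact subset of
$\{\Imag z>-\nu_0\}$ and $h$ is small, then
$$
P_Q=h^2P(\omega)-iQ:\mathcal X^s\to H^{s-1}(X)
$$
has an inverse which is polynomially bounded in $h^{-1}$.
\end{prop}

Part~2 is the nontrapping estimate with complex absorption. It applies
because a half-bicharacteristic which avoids the elliptic set of $Q$ is a
nontrapped half-bicharacteristic of $g_0$. Since the perturbation is
supported in the elliptic region, $\mathcal X^s$ does not depend on $g$,
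and $P(\omega)$ is a continuous affine function of $G$. So $R(\omega)$
depends continuously on $g$ away from its poles.

Let $\Sigma=\{p=0\}\cap T^*\Omega$. Its fibers $\Sigma_x$ are ellipsoids
surrounding the origin. Let $\tilde p$ be the function which is
homogeneous of degree one in $\xi$ and equal to 1 on $\Sigma$, and let
$H$ be its Hamiltonian field. The flow $e^{tH}$ on $\Sigma$ is the null
geodesic flow parametrized by $t$. By Euler's identity,
\begin{equation}\label{e:time}
dt=\xi\,dx\quad\text{along trajectories in }\Sigma.
\end{equation}
Denote by $K\subset\Sigma$ the trapped set.

\begin{prop}\label{l:trapping}
Fix a large integer $n_0$. If $a_0$ is small, and $\mathcal U$ is small
depending on $a$ and $n_0$, then the following holds for
$g\in\mathcal U$.

1. $K$ is a compact three-dimensional $C^{n_0}$ manifold lying over
$\Omega_0$, which depends continuously on $g$ in $C^{n_0}$. There is a
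continuous invariant splitting
$$
T_K(T^*X)=E_c\oplus E_u\oplus E_s,\quad
E_c=TK\oplus\mathbb R\,\xi\partial_\xi,
$$
where $E_u,E_s$ are lines spanning the symplectic complement of $E_c$,
and
$$
C^{-1}e^{0.9\mu_0t}\leq\|de^{tH}|_{E_u}\|\leq Ce^{1.1\mu_0t},\quad t\geq0.
$$

2. There are $C^2$ functions $\psi_\pm$ on a compact neighborhood
$$
U_0=\{|\psi_+|,|\psi_-|,|\tilde p-1|\leq\delta_1\}
$$
of $K=\{\psi_+=\psi_-=0\}\cap\Sigma$ such that
$H\psi_\pm=\mp c_\pm\psi_\pm$ with $c_\pm\geq c>0$, and
$d\psi_-|_{E_u}\neq0$. Every point of
$\{\psi_+=0\}\cap\Sigma\setminus K$ leaves $T^*\overline{X'}$ in finite
time under the forward flow of $H_p$.

3. For $|\Imag\omega+\frac34\mu_0|\leq\frac18\mu_0$ and $|\Real\omega|$
large, there are no QNMs and $R_\chi(\omega)$ is polynomially bounded.
\end{prop}

Part~1 is the normal hyperbolicity of Kerr--de Sitter trapping and its
stability; see~\cite{h-p-s}, \cite[Section~5.2]{nhp},
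and~\cite[Section~3]{kdsu}. The functions $\psi_\pm$ are given
by~\cite[Lemma~5.1]{nhp}. The rays in the last statement of part~2 are
not trapped in the future, so they reach the region where $g=g_0$ and
cross a future horizon, beyond which $r$ is monotone. Part~3 is contained
in~\cite[Theorem~3]{kdsu}.

\subsection{Reduction to a single ray}

\begin{defi}\label{d:ray}
Let $\gamma(t)=e^{tH}(\gamma(0))$ be a trajectory in $K$, and put
$L(t)=\log\|de^{tH}|_{E_u(\gamma(0))}\|$. We call $\gamma$ a transition
ray with rates $\mu_-<\mu_+$ if
\begin{enumerate}
\item[(T1)] $\gamma(0)$ is not a limit point of $\gamma(t)$ as $t\to\pm\infty$;
\item[(T2)] $\log\|de^{tH}|_{E_c(\gamma(0))}\|=o(|t|)$ as $t\to\pm\infty$;
\item[(T3)] $L(t)/t\to\mu_\pm$ as $t\to\pm\infty$.
\end{enumerate}
\end{defi}

The next two propositions are proved in Sections~\ref{s:dynamics}
and~\ref{s:quasimodes}, respectively.

\begin{prop}[Dynamical lemma]\label{l:dynamical}
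Let $0<|a|<a_0$ and let $\mathcal U$ be small. There are a residual set
$\mathcal R_0\subset\mathcal U$ and a continuous action
$(c,g)\mapsto g_c$ of $\mathbb R$ on $\mathcal G$ with the following
property. For each $g\in\mathcal R_0$, the metric $g_c$ has a transition
ray for all $c$ such that $g_c\in\mathcal U$, with at most one exception.
\end{prop}

\begin{prop}[Quasimode lemma]\label{l:quasimode}
Assume that $g\in\mathcal U$ has a transition ray with rates $\mu_\pm$.
Let $J$ be as in~\eqref{e:J} and fix $N$. If $-\Imag\omega\in J$ and
$\Real\omega$ is large enough, then there is
$u_\omega\in C^\infty(\overline X)$ with
$$
\|P(\omega)u_\omega\|_{H^N(X)}\leq|\omega|^{-N},\quad
\|\chi u_\omega\|_{H^{-N}}\geq1.
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:resolvent}]
Suppose first that $g$ has a transition ray. Complex conjugation takes
$P(\omega)$ to $P(-\bar\omega)$, so we may assume that
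$h^{-1}=\Real\omega>0$. Take $u_\omega$ from
Proposition~\ref{l:quasimode}, with a large number $N'$ in place of $N$,
and put
$$
u'=u_\omega-h^2P_Q^{-1}P(\omega)u_\omega,\quad
f'=P(\omega)u'=-iQP_Q^{-1}P(\omega)u_\omega.
$$
Then $f'=\chi f'$, so $\chi u'=R_\chi(\omega)f'$. The operator $Q$ is
polynomially bounded between any two Sobolev spaces. Hence for $N'$ large
we have $\|\chi u'\|_{H^{-N}}\geq\frac12$ and
$\|f'\|_{H^N}\leq\frac12|\omega|^{-N}$. This proves~\eqref{e:lower}.

Let $\mathcal B\subset\mathcal U$ be the set of metrics for which the
conclusion of the theorem holds. For fixed $J,C$ and large $N$,
condition~\eqref{e:lower} is closed in $g$. We may take $\mu_\pm$ rational
and $J$ an interval with rational endpoints, so $\mathcal B$ is a Borel
set. Consider the Borel set
$$
\mathcal E=\{(g,c)\in\mathcal U\times\mathbb R:
g_c\in\mathcal U\setminus\mathcal B\}.
$$
Its slice over each $g\in\mathcal R_0$ has at most one point, so
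$\mathcal E$ is meager by the Kuratowski--Ulam theorem. The image of
$\mathcal E$ under the homeomorphism $(g,c)\mapsto(g_c,c)$ is meager as
well. The slice of this image over any point of
$\mathcal U\setminus\mathcal B$ contains a neighborhood of $c=0$. By the
same theorem, $\mathcal U\setminus\mathcal B$ is meager.
\end{proof}

\subsection{Failure of expansions}

We pass from operator norms to individual waves by uniform boundedness.

\begin{prop}\label{l:ubp}
Let $\omega_n$ be a sequence with $|\omega_n|\to\infty$ and
$\Imag\omega_n$ bounded. Let $A_n$ be continuous operators
$C^\infty(\Omega)\to\mathcal D'(\Omega)$ with kernels supported in
$(\supp\chi)^2$ and $\|A_n\|_n\geq|\omega_n|^n$. Then there are
$\psi\in C_0^\infty(0,1)$ and $f_0,\phi\in C_0^\infty(\Omega)$ such that
$\hat\psi(\omega_n)\langle A_nf_0,\phi\rangle$ is not bounded by any
power of $|\omega_n|$.
\end{prop}
\begin{proof}
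Otherwise the forms
$|\omega_n|^{-n/2}\hat\psi(\omega_n)\langle A_nf_0,\phi\rangle$ are
pointwise bounded. By the Banach--Steinhaus theorem they are
equicontinuous on functions with fixed compact supports. Substituting
$\psi(t)=e^{-i\omega_nt}\psi_0(t)$ with $\int\psi_0=1$, we get
$\|A_n\|_k\leq C|\omega_n|^{k+n/2}$ for some $k$. This is impossible for
large $n$, since $\|A_n\|_n\leq\|A_n\|_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:waves}]
Let $\mathcal R$ be the intersection of $\mathcal B$ with the residual
set of Proposition~\ref{l:simple}. We use the a priori bounds of
Proposition~\ref{l:apriori}, with its exponent $N_0$ and its sequence
$\lambda_n$.

1. Take $\lambda_*$ so large that the half-strip
$$
\mathcal S=\{\Real\omega\geq\lambda_*,\
-\tfrac34\mu_0\leq\Imag\omega\leq C_e+1\}
$$
has no QNMs within a fixed distance of its boundary. This is possible by
part~3 of Proposition~\ref{l:trapping}. Let $\Pi_j$ be the residue of
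$R_\chi$ at $\omega_j\in\mathcal S$. We claim that no bound
$\|\Pi_j\|_N\leq C|\omega_j|^N$ holds.

Assume that one does, with $N$ large. The number of poles grows
polynomially, so for $M$ large
$$
F(\omega)=\omega^{-M}R_\chi(\omega)
-\sum_{\omega_j\in\mathcal S}{\omega_j^{-M}\Pi_j\over\omega-\omega_j}
$$
is well defined and holomorphic in $\mathcal S$, and $\|F\|_N$ is bounded
on $\partial\mathcal S$. On the segments $\Real\omega=\lambda_n$ we have
$\|F\|_N\leq C\exp(\lambda_n^{N_0})$. Apply the maximum principle to
$\exp(-\varepsilon e^{c\omega})F(\omega)$, with $c>0$ small and fixed, and let
$\varepsilon\to0$. It follows that $\|F\|_N$ is bounded in $\mathcal S$.
Therefore
$$
\|R_\chi(\omega)\|_N\leq C|\omega|^{M+N_0},\quad
\omega\in\mathcal S,\ \Real\omega=\lambda_n.
$$
This contradicts Theorem~\ref{t:resolvent} with $m=0$, since
$\mu_+/2<\frac34\mu_0$.

We can thus apply Proposition~\ref{l:ubp} to a sequence of residues. For
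$f=\psi(t)\chi f_0$ we have $c_j=-i\hat\psi(\omega_j)\Pi_jf_0$, which
proves part~1.

2. Use Proposition~\ref{l:apriori} with $\nu_0=\nu+1$. By
Theorem~\ref{t:resolvent}, Proposition~\ref{l:ubp} applies to a
subsequence of $R_\chi(\lambda_n-i\nu)$. It gives $f=\psi(t)\chi f_0$ and
$\phi$ such that the values $F(\lambda_n)$ of
$$
F(\lambda)=\langle R(\lambda-i\nu)\hat f(\lambda-i\nu),\chi\phi\rangle
$$
are not polynomially bounded. Assume that~\eqref{e:splitting} holds and
put $w=e^{\nu t}(u-v)$. Then $w$ is a tempered function of $t$ with
values in $\mathcal X^s$, and
$P(\lambda-i\nu)\hat w(\lambda)=\hat f(\lambda-i\nu)$. Thus
$F=\langle\hat w,\chi\phi\rangle$ on every real interval free of poles.

For $k$ large, $(1+t^2)^{-k}\langle w(t),\chi\phi\rangle$ is integrable.
Its Fourier transform $W$ is bounded on $\mathbb R$ and solves
$$
(1-\partial_\lambda^2)^kW=F,\quad|\lambda-\lambda_n|<\lambda_n^{-N_0}.
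$$
By variation of constants, $W$ extends holomorphically to the disc
$|\lambda-\lambda_n|<\lambda_n^{-N_0}$, where
$|W|\leq\exp(C\lambda_n^{N_0})$. The two constants theorem in each
half-disc gives
$$
\log|W(\lambda)|\leq C+C\lambda_n^{2N_0}|\Imag\lambda|,\quad
|\lambda-\lambda_n|\leq\tfrac12\lambda_n^{-N_0}.
$$
So $W$ is uniformly bounded on the discs
$|\lambda-\lambda_n|\leq\lambda_n^{-2N_0}$. Cauchy's estimates give
$|F(\lambda_n)|\leq C\lambda_n^{4kN_0}$, a contradiction.
\end{proof}

\section{Preliminaries}\label{s:prelim}

\subsection{A priori bounds on the resolvent}

The following estimate is of a standard type. Its use together with the
maximum principle goes back to Tang--Zworski~\cite{t-z} and the works
cited there.

\begin{prop}\label{l:apriori}
Fix $g\in\mathcal U$ and $\nu_0>0$, and let $s$ be large. There is $N_0$
such that in the strip $-\nu_0\leq\Imag\omega\leq C_e+1$:
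\begin{enumerate}
\item the number of QNMs with $|\omega|\leq\lambda$ is $O(\lambda^{N_0})$;
\item for some sequence $\lambda_n\to+\infty$, the sets
$|\Real\omega-\lambda_n|\leq\lambda_n^{-N_0}$ contain no QNMs, and
$\|R(\omega)\|_{H^{s-1}\to H^s}\leq\exp(\lambda_n^{N_0})$ on them.
\end{enumerate}
\end{prop}
\begin{proof}
Apply Proposition~\ref{l:vasy} with $\nu_0+2$. Let $\omega=h^{-1}+z$,
where $|\Real z|\leq2$ and $-\nu_0-1\leq\Imag z\leq C_e+2$. Then
$$
h^2P(\omega)=(I+\mathcal K(z))P_Q,\quad\mathcal K(z)=iQP_Q^{-1},
$$
and the trace norm of $\mathcal K(z)$ on $H^{s-1}(X)$ is polynomially
bounded. So $D(z)=\det(I+\mathcal K(z))$ satisfies
$\log|D(z)|\leq h^{-C}$. At $z=iC_e$ we have
$(I+\mathcal K)^{-1}=I-ih^{-2}QR(\omega)$, and therefore
$\log|D(iC_e)|\geq-h^{-C}$. In a slightly smaller rectangle, Jensen's
formula bounds the number of zeros of $D$ by $O(h^{-C})$. Cartan's
estimate gives $\log|D(z)|\geq-h^{-C-1}$ there, at distance at least
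$h^{C+1}$ from the zeros. It remains to choose a vertical band avoiding
the zeros, by the pigeonhole principle, and to use the inequality
$\|(I+\mathcal K)^{-1}\|\leq e^{\|\mathcal K\|_{\rm tr}}/|D|$.
\end{proof}

\subsection{Twist maps}

Let $\mathbb A=(\mathbb R/2\pi\mathbb Z)_\varphi\times[k_1,k_2]_I$. Let
$F$ be an exact area preserving map defined near $\mathbb A$ and
sufficiently $C^{n_0}$ close to
$$
(\varphi,I)\mapsto(\varphi+\Phi_0(I),I),\quad\Phi_0'\neq0,
$$
with $n_0$ large. By an invariant circle we mean a homotopically
nontrivial one contained in $\mathbb A$. We call it rational or
irrational according to its rotation number divided by $2\pi$. An
irrational circle carries exactly one invariant probability measure. We
use the following known results.

\begin{prop}\label{l:twist}
1. (Moser~\cite{mo}.) There are two invariant circles with different
rotation numbers.

2. (Birkhoff; see~\cite[Chapter~13]{k-h}.) Invariant circles are graphs
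over $\varphi$, with a uniform Lipschitz constant. Circles with different
rotation numbers are disjoint, and are ordered monotonically by these
numbers.

3. (Mather~\cite[Theorem~4.1]{ma}.) Let $C_1,C_2$ be disjoint irrational
invariant circles such that the closed annulus between them contains no
other invariant circle. Then there is an orbit whose $\alpha$-limit set
lies in $C_1$ and whose $\omega$-limit set lies in $C_2$. The same holds
with $C_1$ and $C_2$ exchanged.

4. (Arnaud--Berger~\cite{a-b}.) The Lyapunov exponents of the invariant
measure on an irrational invariant circle are zero.
\end{prop}

\subsection{Wave packets}\label{s:packets}

Let $\Op_h$ denote the Weyl quantization on $\mathbb R^3$. Let
$B=\Op_h(b_h)$, where $b_h\sim b+hb_1+\dots$ is a compactly supported
classical symbol and $b$ is real. Then $\|e^{-itB/h}\|\leq e^{C|t|}$ on
$L^2$.

We first recall the quadratic approximation used for Gaussian beams;
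see~\cite{c-r}. Let $\gamma(t)$ be a trajectory of $H_b$ and $S_0$ a
symplectic matrix. Composing a dilation, a metaplectic operator, and a
phase space translation, we get a unitary operator $\mathcal M_0$ such
that for all symbols $c$,
\begin{equation}\label{e:frame}
\mathcal M_0^{-1}\Op_h(c)\mathcal M_0
=\Op_1\big(W\mapsto c(\gamma(0)+h^{1/2}S_0W)\big).
\end{equation}
Let $b^{(2)}_t$ be the Taylor polynomial of degree two of $b$ at
$\gamma(t)$, and define the unitary family $V(t)$ by
\begin{equation}\label{e:quadratic}
(hD_t+\Op_h(b^{(2)}_t))V(t)=0,\quad V(0)=I.
\end{equation}
Egorov's theorem is exact for quadratic Hamiltonians. Thus
$V(t)\mathcal M_0$ satisfies~\eqref{e:frame} with $\gamma(t)$ and
$de^{tH_b}S_0$ in place of $\gamma(0)$ and $S_0$.

Next, let $\phi_\rho$ be the normalized Gaussian coherent state at
$\rho\in T^*\mathbb R^3$. The map
$\mathcal Tf(\rho)=(2\pi h)^{-3/2}\langle f,\phi_\rho\rangle$ is an
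isometry into $L^2(T^*\mathbb R^3)$. We say that $f=f(h)$ is
\emph{concentrated} on a set $D=D(h)$ if it is polynomially bounded in
$L^2$ and $\mathcal Tf=O(h^\infty)$ in $L^2(T^*\mathbb R^3\setminus D)$.

\begin{prop}\label{l:pseudo-orbit}
Fix $\chi_1\in C_0^\infty(\mathbb R^3)$ and $\tau>0$, and let $f_0$ be
concentrated on $D_0$. Put $f_{j+1}=\chi_1e^{-i\tau B/h}f_j$. Let
$D_{j+1}$ consist of the points within $h^{0.45}$ of $e^{\tau H_b}(D_j)$
whose base points are within $h^{0.45}$ of $\supp\chi_1$. Then, uniformly
for $j=O(\log(1/h))$ and $0\leq t\leq\tau$, the function $f_j$ is
concentrated on $D_j$, and $e^{-itB/h}f_j$ is concentrated within
$h^{0.45}$ of $e^{tH_b}(D_j)$.
\end{prop}
\begin{proof}
Propagation of coherent states for bounded times~\cite{c-r} gives
$$
|\langle e^{-itB/h}\phi_\rho,\phi_{\rho'}\rangle|
\leq C_N(1+h^{-1/2}|\rho'-e^{tH_b}(\rho)|)^{-N}.
$$
(The imaginary part of $b_h$ only contributes a bounded
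pseudodifferential factor to the propagator.) After multiplication by
$\chi_1$ there is also rapid decay, on the scale $h^{1/2}$, away from
$\supp\chi_1$. Let $\varepsilon_j$ be the $L^2$ norm of $\mathcal Tf_j$
outside $D_j$. By Schur's test,
$\varepsilon_{j+1}\leq C\varepsilon_j+C_Nh^N\|f_j\|$, with $C$
independent of $N$ and $j$. Since $C^j$ and $\|f_j\|$ are bounded by a
fixed power of $h^{-1}$, we get $\varepsilon_j=O(h^\infty)$. One more
step gives the last statement.
\end{proof}

\section{Dynamical problem}\label{s:dynamics}

\subsection{Outline of the proof}

In this section we prove Proposition~\ref{l:dynamical}. We first show
that on part of $K$ the return map to the equatorial plane is a twist
map. We then show that for generic $g$ this map has no rational invariant
circles, and so has a zone of instability with irrational boundary
circles. Finally, we deform the metric in a way that changes the travel
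times of the rays in this zone but not the rays themselves. The expansion
rates per unit time on the two boundary circles can then agree for only
one value of the deformation parameter.

\subsection{The return map}

Consider first $g_0$, and write $k=\xi_\varphi$. On $\Omega$, the symbol
$p$ is a positive multiple of
$$
p_0=\Delta_r\xi_r^2-{(1+\alpha)^2\over\Delta_r}(r^2+a^2-ak)^2
+\Delta_\theta\xi_\theta^2
+{(1+\alpha)^2\over\Delta_\theta\sin^2\theta}(k-a\sin^2\theta)^2,
$$
where
$$
\alpha={\Lambda a^2\over3},\quad
\Delta_r=(r^2+a^2)\Big(1-{\Lambda r^2\over3}\Big)-2M_0r,\quad
\Delta_\theta=1+\alpha\cos^2\theta.
$$
On $K$ we have $\xi_r=0$, and $r=3M_0+O(a)$ is an analytic function of
the conserved quantity $k$. The latter ranges over an interval
$[k_-,k_+]$, where $k_\pm=\pm\mu_0^{-1}+O(a)$ correspond to the two
equatorial orbits. On the section $K\cap\{\theta=\pi/2,\ \xi_\theta>0\}$
the return map is
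$$
(\varphi,k)\mapsto(\varphi+\Theta(k),k),\quad k_-<k<k_+.
$$
The precession angle $\Theta$ is real analytic in $k$. We normalize it to
be continuous in $a$ and zero for $a=0$.

\begin{prop}\label{l:precession}
We have
$$
\Theta(k_+)-\Theta(k_-)={10\pi a^2\over9M_0^2}+O(a^3).
$$
In particular, $\Theta$ is not constant for $0<|a|<a_0$.
\end{prop}
\begin{proof}
The limits at the endpoints are $\Theta(k_\pm)=\pm2\pi(q_\pm-1)$, where
$q_\pm$ is the ratio of $|\dot\varphi|$ on the equatorial orbit to the
frequency of small oscillations in $\theta$. Put
$$
j=k_\pm-a,\quad\kappa={a\over j},\quad w=1-\alpha+2\kappa,\quad
\varepsilon={a^2\over27M_0^2}.
$$
The radius of the orbit is a double root of
$$
(r^2-aj)^2-j^2\Delta_r=j^2r\big((j^{-2}+\Lambda/3)r^3-wr+2M_0\big).
$$
Hence $r=3M_0/w$ and $\kappa^2+\alpha=\varepsilon w^3$. With
$y=\theta-\pi/2$, the part of $p_0$ quadratic in $(y,\xi_\theta)$ is
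$\xi_\theta^2+(1+\alpha)^2j^2wy^2$. Also
$\partial_kp_0=2(1+\alpha)^2j(1-aj/r^2)^{-1}$ on the orbit. Therefore
$$
q_\pm=(1+\alpha)w^{-1/2}(1-3\varepsilon w^2/\kappa)^{-1}.
$$
Put $\kappa_0=a\mu_0$, so that $\kappa_0^2=\varepsilon-\alpha$. Modulo
$O(a^3)$ we find $\kappa=\pm\kappa_0+3\varepsilon$ and
$$
(1+\alpha)w^{-1/2}=1\mp\kappa_0-\tfrac32\varepsilon,\quad
(1-3\varepsilon w^2/\kappa)^{-1}=1\pm3\varepsilon/\kappa_0+12\varepsilon.
$$
Thus
$q_\pm=1\pm(3\varepsilon/\kappa_0-\kappa_0)+\frac{15}2\varepsilon+O(a^3)$,
which gives the result.
\end{proof}

The term of first order in $q_\pm$ corresponds to the Zeeman splitting
of~\cite[Theorem~1]{zeeman}. The twist appears only at the next order.

Fix $a$ with $0<|a|<a_0$. By analyticity, $\Theta'\neq0$ on some interval
$[k_1,k_2]\subset(k_+/2,k_+)$. The corresponding rays stay away from the
axis and have $\dot\varphi>0$, provided $a_0$ is small. Let $T$ be the
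return time and $\Phi=\int d\varphi$ the total increase of $\varphi$
between two returns. By~\eqref{e:time},
$T-k\Phi=\oint\xi_\theta\,d\theta>0$. Shortening the interval, we may
assume that on this part of the section
\begin{equation}\label{e:positive}
T-k'\Phi>0\quad\text{for all }k'\in[k_1,k_2].
\end{equation}

Now let $g\in\mathcal U$. By Proposition~\ref{l:trapping}, $(\varphi,k)$
are still coordinates on the section near $\{k_1\leq k\leq k_2\}$, and
the restriction of $\xi\,dx$ to it is close to $k\,d\varphi$. Integrating
its $dk$ component in $k$, we write this restriction as
$I\,d\varphi+d\sigma$, where $I$ is close to $k$. We use $(\varphi,I)$ as
coordinates and put $\mathbb A=\{k_1\leq I\leq k_2\}$. The flow preserves
$\xi\,dx$, so by~\eqref{e:time} the return map
$F(\varphi,I)=(\varphi',I')$, $\varphi'=\varphi+\Phi$, satisfies
\begin{equation}\label{e:exact}
I'\,d\varphi'-I\,d\varphi=d(T+\sigma-\sigma\circ F).
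\end{equation}
Thus $F$ is exact and area preserving. We take $\mathcal U$ so small that
Proposition~\ref{l:twist} applies to $F$, that~\eqref{e:positive} holds
on $\mathbb A$, and that the rays between consecutive returns have
$\dot\varphi>0$ and lie over a fixed compact set
$\Omega_1\subset\Omega_0$ disjoint from the axis.

\subsection{A zone of instability}

\begin{prop}\label{l:ks}
The set $\mathcal R_0$ of metrics $g\in\mathcal U$ for which $F$ has no
rational invariant circle is residual.
\end{prop}
\begin{proof}
Fix a rational number $n/q$ in lowest terms. Let $Z$ be the set of
metrics which have an invariant circle with rotation number $2\pi n/q$.
It is closed by the uniform Lipschitz bound. We show that its interior is
empty by the Kupka--Smale argument (see~\cite{ro} for the Hamiltonian
case). For this we must check that metric perturbations provide enough
freedom.

Let $\gamma$ be a closed trajectory, or one asymptotic in both directions
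to closed trajectories. Assume that its closure lies over $\Omega_0$ and
in $\{\dot\varphi>0\}$. Distinct points of the ellipsoid $\Sigma_x$ with
$\dot\varphi>0$ have linearly independent velocities. So any two compact
arcs in $\overline\gamma$ have only finitely many pairs of distinct
points with the same projection to $X$. Consequently $\gamma$ contains an
arc $\gamma_0$ whose projection is embedded and is not met by the rest of
$\overline\gamma$. (In the asymptotic case, first avoid the limiting
closed trajectories; only a compact part of $\gamma$ then matters.)

Consider functions $p_1$ which are affine in $\xi$, vanish on $\gamma_0$,
and are supported over a small neighborhood of a compact subarc of its
projection. These are allowed variations of $p$. Along $\gamma_0$,
$dp_1$ can be any compactly supported section of the conormal bundle of
$\gamma_0$. So $H_{p_1}$ is an arbitrary compactly supported section of
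$T\Sigma$ along $\gamma_0$. By the variational equation, we can displace
the trajectory leaving $\gamma_0$ in any transversal direction, to first
order, without changing the flow near the rest of $\overline\gamma$.

Apply this first to the periodic orbits of $F$ in $\mathbb A$ of type
$n/q$. They form a compact set and have minimal period $q$. By parametric
transversality, applied to the smooth return map to the four-dimensional
section $\Sigma\cap\{\theta=\pi/2\}$, they are all nondegenerate for an
open dense set of metrics. There are then finitely many of them, and they
persist under perturbations. Apply the same argument to compact pieces of
the stable and unstable manifolds in $\Sigma$ of those which are
hyperbolic. For a dense set of metrics, all homoclinic and heteroclinic
trajectories between them which lie over $\Omega_0$ and in
$\{\dot\varphi>0\}$ are transversal, and hence countable in number.

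Such a metric is not in $Z$. Indeed, suppose it has an invariant circle
with rotation number $2\pi n/q$. At a periodic point on the circle,
$dF^q$ preserves the cone of right-hand tangent directions of a Lipschitz
graph, so it has a positive eigenvalue. Being nondegenerate, this point
is hyperbolic. All the remaining points of the circle, which form
uncountably many orbits, are then homoclinic or heteroclinic. This is a
contradiction.
\end{proof}

Fix $g\in\mathcal R_0$. Choose $\varrho\in2\pi\mathbb Q$ between the
rotation numbers of the two circles in part~1 of
Proposition~\ref{l:twist}. The invariant circles in the closed annulus
between these two split into two families, with rotation numbers less
than and greater than $\varrho$. Both families are compact, since the
rotation number is continuous and the value $\varrho$ is not attained.
One family lies below the other. Let $C_1$ be the upper envelope of the
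lower family, and $C_2$ the lower envelope of the upper one. These are
disjoint irrational invariant circles, and there is no other invariant
circle in the closed annulus which they bound.

For $\rho\in\mathbb A$, let $\ell(\rho)$ be the logarithm of the
expansion of $E_u$ between $\rho$ and $F(\rho)$. Denote by
$\ell_j,T_j,\Phi_j$ the means of the continuous functions $\ell,T,\Phi$
with respect to the invariant measure on $C_j$. Note that $\ell_j>0$.

\begin{prop}\label{l:connecting}
If $\ell_1/T_1\neq\ell_2/T_2$, then $g$ has a transition ray.
\end{prop}
\begin{proof}
By Mather's theorem, there is an orbit going from the circle with the
smaller ratio to the circle with the larger one. Let $\gamma$ be the
corresponding ray, with $\gamma(0)$ in the section. Since $\gamma(0)$
lies on neither circle, (T1) holds. The empirical measures of each half
of the orbit converge to the unique invariant measure on the limiting
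circle, which gives (T3).

Let $\varepsilon>0$. The Lyapunov exponents on $C_j$ vanish, so for some
$n_1$ the mean of $\log\|dF^{\pm n_1}\|$ on each $C_j$ is less than
$\varepsilon n_1$. Subadditivity and the convergence of empirical measures
give $\limsup|n|^{-1}\log\|dF^n(\gamma(0))\|\leq\varepsilon$ as
$n\to\pm\infty$. Thus $dF^n(\gamma(0))$ grows subexponentially. So does
the differential of the $n$-th return time, which is a sum of $|n|$ terms
$dT\circ dF^i$. The remaining directions $H$ and $\xi\partial_\xi$ of
$E_c$ are invariant vector fields. This gives (T2).
\end{proof}

\subsection{Separating the expansion rates}

The next proposition is a form of the strict convexity of the mean action
in Aubry--Mather theory.

\begin{prop}\label{l:convex}
There is no $\kappa>0$ with $(T_1,\Phi_1)=\kappa(T_2,\Phi_2)$.
\end{prop}
\begin{proof}
Write $C_j=\{I=I_j(\varphi)\}$, and let $\bar I_j\in[k_1,k_2]$ be the
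mean of $I_j$ with respect to $d\varphi/2\pi$. Consider the $C^1$
function
$$
\Psi_j=T+\sigma-\sigma\circ F-\int_\varphi^{\varphi'}I_j(s)\,ds.
$$
Its mean with respect to the invariant measure on $C_i$ is
$T_i-\bar I_j\Phi_i$. By~\eqref{e:exact},
$$
d\Psi_j=(I'-I_j(\varphi'))\,d\varphi'-(I-I_j(\varphi))\,d\varphi.
$$
So $\Psi_j$ is constant on $C_j$. Its value there is
$A_j=T_j-\bar I_j\Phi_j$, which is positive by~\eqref{e:positive}.

Let $\varsigma=\pm1$ be the sign of the twist $\partial_I\varphi'$. The
map $F$ preserves each side of $C_j$, so $\varsigma\partial_I\Psi_j$ has
the sign of $I-I_j(\varphi)$. Hence $\varsigma(\Psi_j-A_j)>0$ on the other
circle. Taking means, we get
$$
\varsigma(T_1-\bar I_2\Phi_1-A_2)>0,\quad
\varsigma(T_2-\bar I_1\Phi_2-A_1)>0.
$$
If $(T_1,\Phi_1)=\kappa(T_2,\Phi_2)$, these inequalities become
$\varsigma(\kappa-1)A_2>0$ and $\varsigma(\kappa^{-1}-1)A_1>0$, which are
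incompatible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{l:dynamical}]
Take a smooth 1-form $\vartheta$ compactly supported in $\Omega_0$ and
equal to $d\varphi$ near $\Omega_1$. Define $g_c$ by
$$
G_c(x;\tau,\xi)=G(x;\tau,\xi+c\tau\vartheta(x)).
$$
This is a continuous action of $\mathbb R$ on $\mathcal G$. The
translation $\xi\mapsto\xi+c\vartheta$ maps the set $\Sigma$ of $g$ onto
that of $g_c$. Near $\Omega_1$ it is symplectic, since $\vartheta$ is
closed there, so it maps trajectories to trajectories up to
parametrization.

Let $g\in\mathcal R_0$ and $g_c\in\mathcal U$. The translation carries
the invariant region of $K$ generated by the annulus between $C_1$ and
$C_2$ into the trapped set of $g_c$. It conjugates the return maps and
their differentials in all directions. Hence the numbers $\ell_j$ do not
change, while by~\eqref{e:time} the mean return times become
$T_j+c\Phi_j$. By the proof of Proposition~\ref{l:connecting}, $g_c$ has
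a transition ray unless
$$
(T_1+c\Phi_1)/\ell_1=(T_2+c\Phi_2)/\ell_2.
$$
If this held for two values of $c$, we would have
$(T_1,\Phi_1)=(\ell_1/\ell_2)(T_2,\Phi_2)$, contradicting
Proposition~\ref{l:convex}.
\end{proof}

\section{Quasimode problem}\label{s:quasimodes}

\subsection{Normalization}

In this section we prove Proposition~\ref{l:quasimode}. Write
$\omega=h^{-1}-i\nu$ with $\nu\in J$; all estimates are uniform in $\nu$.
We build a beam along the transition ray, cut it off at distance
$h^{0.4}$ in the unstable direction, and then transport the error caused
by the cutoff out through the horizons.

Let $\mathcal O\subset\{p=0\}$ be the union of the forward trajectories
of the set $\{\psi_+=0\}\cap\Sigma$, followed until they leave
$T^*\overline{X'}$. This set contains $K$, and it is compact by part~2 of
Proposition~\ref{l:trapping}. Take a real compactly supported symbol $e$
with $e>0$ on $\mathcal O$ and $e^2p=\tilde p-1$ on $U_0$. Let $E$ be a
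compactly supported selfadjoint operator equal to $\Op_h(e)$ modulo
$O(h^\infty)$. Modulo $O(h^\infty)$, the operator
$$
B=Eh^2P(\omega)E
$$
has the form considered in Section~\ref{s:packets}, with $b=e^2p$. In
particular, $H_b=H$ on $U_0$.

The operator $P(h^{-1})$ is symmetric. By homogeneity, on $K$ we have
$$
e^2\partial_\lambda G(x;-\lambda,\xi)|_{\lambda=1}
=-e^2\xi\cdot\partial_\xi p=-1.
$$
Substituting $\lambda=1-ih\nu$, we see that on the transition ray
\begin{equation}\label{e:subprincipal}
b(\gamma(t))=0,\quad b_1(\gamma(t))=\beta(t)+i\nu,\quad\beta(t)\in\mathbb R.
\end{equation}

\subsection{A beam along the transition ray}

We call a function of $t$ \emph{slow} if it is $O(e^{\varepsilon|t|})$
for every $\varepsilon>0$. On any interval $|t|\leq M\log(1/h)$, a slow
function is $O(h^{-\varepsilon})$ for every $\varepsilon>0$.

Write $W=(Y,Z,\eta,\zeta)$, where $Y\in\mathbb R^2$, $Z\in\mathbb R$, and
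$\eta,\zeta$ are the dual variables. Choose a symplectic matrix $S_0$
which maps the $(Y,\eta)$ space to $E_c(\gamma(0))$, the vector
$\partial_Z$ to a unit vector in $E_u$, and $\partial_\zeta$ into $E_s$.
In the notation of Section~\ref{s:packets}, put
$$
\mathcal M(t)=V(t)\mathcal M_0\mathcal D(t),\quad
\mathcal D(t)u(Y,Z)=e^{L(t)/2}u(Y,e^{L(t)}Z).
$$
This unitary operator satisfies~\eqref{e:frame} with $\gamma(t)$ in place
of $\gamma(0)$ and with the matrix
$$
S(t)W=de^{tH}S_0(Y,e^{-L(t)}Z,\eta,e^{L(t)}\zeta).
$$
The vector $e_u(t)=S(t)\partial_Z\in E_u$ has unit length. The vector
$S(t)\partial_\zeta\in E_s$ is bounded, since its symplectic product with
$e_u(t)$ is constant. By (T2), $S(t)$ is slow, and so is $S(t)^{-1}$
because $S(t)$ is symplectic.

By~\eqref{e:quadratic},
\begin{multline}\label{e:conjugated}
{i\over h}\mathcal M(t)^{-1}(hD_t+B)\mathcal M(t)\\
=\partial_t+\dot L\,(Z\partial_Z+\tfrac12)
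+{i\over h}\Op_1\big((b_h-b_t^{(2)})(\gamma(t)+h^{1/2}S(t)W)\big).
\end{multline}
By~\eqref{e:subprincipal}, the Taylor series of the last term is
\begin{equation}\label{e:taylor}
i\beta(t)-\nu+\sum_{j\geq1}h^{j/2}A_j(t),
\end{equation}
where $A_j(t)$ is the quantization of a polynomial in $W$ of degree at
most $j+2$, with slow coefficients. Put
$$
\mathfrak a(t)=\exp\Big(\nu t-(m+\tfrac12)L(t)-i\int_0^t\beta(s)\,ds\Big).
$$
By (T3) and~\eqref{e:J}, there is $c>0$ such that
\begin{equation}\label{e:decay}
|\mathfrak a(t)|\leq Ce^{-c|t|},\quad t\in\mathbb R.
\end{equation}
The series $\mathfrak a(t)\sum_jh^{j/2}w_j$ is formally annihilated
by~\eqref{e:conjugated} if
\begin{equation}\label{e:transport}
\big(\partial_t+\dot L\,(Z\partial_Z-m)\big)w_j=-\sum_{k=1}^jA_kw_{j-k},
\quad j\geq0.
\end{equation}

\begin{prop}\label{l:transport}
The equations~\eqref{e:transport} have a solution with
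$w_0=Z^me^{-|Y|^2/2}$, in which each $w_j$ is $e^{-|Y|^2/2}$ times a
polynomial in $(Y,Z)$ of degree at most $m+3j$ with slow coefficients.
\end{prop}
\begin{proof}
By induction, the right-hand side of~\eqref{e:transport} has the stated
form. For the coefficient of a monomial of degree $n$ in $Z$, we must
solve $\dot y+(n-m)\dot Ly=f$ with $f$ slow. Take
$$
y(t)=\int_{t_n}^te^{-(n-m)(L(t)-L(s))}f(s)\,ds,
$$
where $t_n=-\infty$ for $n>m$, $t_m=0$, and $t_n=+\infty$ for $n<m$. By
Proposition~\ref{l:trapping}, $L(t)-L(s)\geq0.9\mu_0(t-s)-C$ for
$t\geq s$. So the integral converges and $y$ is slow.
\end{proof}

Take $\chi_0\in C_0^\infty(-2,2)$ equal to 1 on $[-1,1]$. For large
constants $n$ and $M$, put $t_h=M\log(1/h)$ and
$$
w(t)=\chi_0(h^{0.1}Z)\sum_{j\leq n}h^{j/2}w_j(t),\quad
U(t)=\mathfrak a(t)\mathcal M(t)w(t),\quad
v_0=\int_{-t_h}^{t_h}U(t)\,dt.
$$

\begin{prop}\label{l:beam}
Given $N_1$, we can choose $n$ and $M$ so that
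$Bv_0=f_0+O_{L^2}(h^{N_1})$, where $f_0$ is concentrated on a set of the
form
$$
D_0=\{C^{-1}h^{0.4}\leq|\psi_-|\leq Ch^{0.4},\
|\psi_+|+|b|\leq Ch^{0.4}\}\cap U_0.
$$
Moreover, $U(t)$ is concentrated within $3h^{0.4}$ of $\gamma(t)$,
uniformly for $|t|\leq t_h$.
\end{prop}
\begin{proof}
Let $|t|\leq t_h$. On the support of the cutoff,
$h^{j/2}|Z|^{3j}\leq C_jh^{j/5}$. Thus each order in $h^{1/2}$, in $w$ or
in~\eqref{e:taylor}, gains a factor $h^{1/5}$, while the slow
coefficients cost an arbitrarily small power of $h$. Also, the
quantization of a polynomial in $W$ of degree $k$ maps $w$ to a function
of norm $O(h^{-k/10-C_m})$, where $C_m$ depends only on $m$.

The remainder of order $k$ in the Taylor expansion of the symbol
in~\eqref{e:conjugated} is bounded, with all its derivatives, by a
multiple of $h^{-1}(h^{1/2}\|S(t)\|\langle W\rangle)^k$. Its quantization
therefore maps $w$ to $O_{L^2}(h^{k/3-C_m-1})$. For $n$ large, we
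conclude from~\eqref{e:transport} that
\begin{equation}\label{e:beam}
(hD_t+B)U(t)=\mathfrak a(t)\mathcal M(t)w'(t)+O_{L^2}(h^{N_1+1}),
\end{equation}
where $w'$ collects the finitely many terms in which $\chi_0$ is
differentiated.

Each of these terms is $\chi_0^{(l)}(h^{0.1}Z)e^{-|Y|^2/2}$, with
$l\geq1$, times a polynomial with polynomially bounded coefficients. The
function $w'$ is thus negligible, in phase space on the unit scale, at
distance more than $h^{-0.01}$ from
$$
\{Y=\eta=0,\ \zeta=0,\ h^{-0.1}\leq|Z|\leq2h^{-0.1}\}.
$$
Now $\mathcal M(t)^{-1}\phi_\rho$ is a Gaussian centered at
$h^{-1/2}S(t)^{-1}(\rho-\gamma(t))$, and
$\|S(t)^{\pm1}\|=O(h^{-0.01})$. Hence $\mathcal M(t)w'(t)$ is
concentrated within $h^{0.45}$ of
$$
\{\gamma(t)+ze_u(t):h^{0.4}\leq|z|\leq2h^{0.4}\}.
$$
Since $|d\psi_-(e_u)|$ is bounded below, this neighborhood lies in $D_0$.
The statement about $U(t)$ follows in the same way. Finally, we
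integrate~\eqref{e:beam} in $t$. By~\eqref{e:decay}, the boundary terms
are $O(h^{cM-C_m})$, which is $O(h^{N_1})$ for $M$ large.
\end{proof}

\subsection{Removing the outgoing error}

\begin{prop}\label{l:outgoing}
There is a function $v_1$ with $Bv_1=f_0+O(h^\infty)$ in $L^2$ on a fixed
neighborhood of $\overline X$. It is concentrated on a set which lies
within $o(1)$ of $\mathcal O$ and at distance at least $C^{-1}h^{0.4}$
from $K$.
\end{prop}
\begin{proof}
Take $\chi_1\in C_0^\infty(X')$ equal to 1 near $\overline X$. Take
$\tau>0$ so small that in time $\tau$ the flow of $H_b$ cannot move a base
point from near $\supp\chi_1$ to $\partial X'$, and multiplies $|\psi_-|$
by less than $3/2$ in $U_0$. Define $f_j$ and $D_j$ as in
Proposition~\ref{l:pseudo-orbit}. Each point of $D_j$ is the end of a
sequence $\rho_0\in D_0,\dots,\rho_j$ with
$|\rho_{i+1}-e^{\tau H_b}(\rho_i)|\leq h^{0.45}$.

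While such a sequence stays in $U_0$, we have
$$
\begin{gathered}
|\psi_-(\rho_{i+1})|\geq e^{c\tau}|\psi_-(\rho_i)|-Ch^{0.45},\\
(|\psi_+|+|b|)(\rho_{i+1})\leq(|\psi_+|+|b|)(\rho_i)+Ch^{0.45}.
\end{gathered}
$$
Since $|\psi_-(\rho_0)|\geq C^{-1}h^{0.4}\gg h^{0.45}$, the numbers
$|\psi_-(\rho_i)|$ grow geometrically. After $O(\log(1/h))$ steps they
reach the interval $[\delta_1/4,\delta_1/2]$, and until then
$|\psi_+|+|b|=o(1)$. At that moment the sequence is $o(1)$ close to a
fixed compact subset of $\{\psi_+=0\}\cap\Sigma\setminus K$. It then
follows a trajectory in $\mathcal O$, at a fixed distance from $K$, and
leaves the part of phase space over a neighborhood of $\supp\chi_1$ after
a bounded number of steps.

Thus $D_{j_*}$ is empty for some $j_*=O(\log(1/h))$, and
$f_{j_*}=O(h^\infty)$. Put
$$
v_1={i\over h}\sum_{j<j_*}\int_0^\tau e^{-itB/h}f_j\,dt.
$$
By Proposition~\ref{l:pseudo-orbit}, $v_1$ is concentrated as claimed.
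Moreover,
$$
Bv_1=\sum_{j<j_*}(f_j-e^{-i\tau B/h}f_j)
=f_0-f_{j_*}-(1-\chi_1)\sum_{j<j_*}e^{-i\tau B/h}f_j,
$$
and the last term vanishes near $\overline X$.
\end{proof}

Put $u=E(v_0-v_1)$. The semiclassical wavefront set of $u$ lies in
$\mathcal O$, where $E$ is elliptic. Applying a compactly microlocalized
parametrix of $E$ to $B(v_0-v_1)$, we get for every fixed $N$
\begin{equation}\label{e:small}
\|h^2P(\omega)u\|_{H^N(X)}=O(h^{N_1-N}).
\end{equation}

\subsection{Lower bound}

It remains to show that no cancellation occurs in the time integral. We
test against
$$
\phi_0=\mathcal M(0)\tilde\phi,\quad\tilde\phi=Z^me^{-(Z^2+|Y|^2)/2},
$$
which is concentrated within $h^{0.45}$ of $\gamma(0)$. By
Proposition~\ref{l:outgoing}, $\langle v_1,\phi_0\rangle=O(h^\infty)$.

Fix a small $t_0>0$. By (T1), $\gamma(t)$ stays away from $\gamma(0)$ for
$|t|\geq t_0$. So $\langle U(t),\phi_0\rangle=O(h^\infty)$ for
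$t_0\leq|t|\leq t_h$.

For $|t|\leq t_0$, write $t=h^{1/2}s$. The function
$\mathcal M(t)^{-1}\phi_0$ is obtained from a bounded family of Schwartz
functions by a phase space translation by
$h^{-1/2}S(t)^{-1}(\gamma(0)-\gamma(t))$. This vector has length
$O(|s|)$. Its $(Y,\eta)$ component has length at least $C^{-1}|s|$,
because $\dot\gamma$ is a nonzero vector in $E_c$. Since $w(t)$ is
uniformly Schwartz in $Y$ and polynomially bounded in $Z$,
$$
\langle U(h^{1/2}s),\phi_0\rangle=O(\langle s\rangle^{-\infty})
$$
uniformly in $h$.

Now fix $s$ and let $h\to0$. The linear function
$l(W)=db(\gamma(0))S_0W$ is nonzero and depends only on $(Y,\eta)$. Since
$b(\gamma(t))=0$, it follows from~\eqref{e:quadratic} that
$\mathcal M(t)^{-1}\phi_0\to e^{is\Op_1(l)}\tilde\phi$ in the Schwartz
space. Also $\mathfrak a(t)w(t)\to w_0$ as tempered distributions. Hence
$$
\langle U(h^{1/2}s),\phi_0\rangle\to
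\langle w_0,e^{is\Op_1(l)}\tilde\phi\rangle
=\pi e^{-|\nabla l|^2s^2/4}\int_{\mathbb R}Z^{2m}e^{-Z^2/2}\,dZ>0.
$$
By dominated convergence,
$|\langle v_0-v_1,\phi_0\rangle|\geq C^{-1}h^{1/2}$ for small $h$.

Near $\gamma(0)$ the operator $E$ is elliptic and $\chi=1$. So
$\phi_0=E\chi\phi_1+O(h^\infty)$ for some $\phi_1$ with
$\|\phi_1\|_{H^N}=O(h^{-N})$, and therefore
\begin{equation}\label{e:large}
\|\chi u\|_{H^{-N}}\geq C^{-1}h^{N+1/2}.
\end{equation}
Take $N_1=3N+4$ and $u_\omega=h^{-N-1}u$. Then~\eqref{e:small}
and~\eqref{e:large} give Proposition~\ref{l:quasimode}.

\appendix
\section{Generic poles have order one}\label{s:simple}

We adapt to metric perturbations the argument of Klopp and
Zworski~\cite{k-z}. Let $R_\Omega(\omega):C_0^\infty(\Omega)\to
C^\infty(\Omega)$ be the restriction of $R(\omega)$.

\begin{prop}\label{l:simple}
For a residual set of $g\in\mathcal U$, every nonzero pole of $R_\Omega$,
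and hence of $R_\chi$, has order one.
\end{prop}
\begin{proof}
Fix a compact set $D\subset\mathbb C\setminus\{0\}$. It suffices to show that
every nonempty open set $\mathcal V\subset\mathcal U$ has a nonempty open
subset on which all poles of $R_\Omega$ in $D$ have order one.

After shrinking $\mathcal V$, there is an open set
$D'\Subset\mathbb C\setminus\{0\}$ containing $D$ whose boundary is free of
QNMs for all $g\in\mathcal V$. The total multiplicity of the QNMs in $D'$
is then locally constant, and we may assume it is constant. The number of
distinct QNMs in $D'$ is bounded and lower semicontinuous. Shrinking
$\mathcal V$ to a neighborhood of a point where this number is maximal, we
may assume that no QNM splits. Each QNM $\omega_j(g)$ is then the mean of
the QNMs inside a fixed small circle, so it depends smoothly on $G$ along
lines. The order of $R_\Omega$ at $\omega_j(g)$ is also bounded and lower
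semicontinuous. Shrinking $\mathcal V$ once more, we make all these orders
constant.

Assume that one of them is $n\geq2$, and let $A\neq0$ be the leading
Laurent coefficient. Add $\varepsilon V$ to $G^{tt}$, where
$V\in C_0^\infty(\Omega_0;\mathbb R)$. This adds $\varepsilon\omega^2V$ to
$P(\omega)$, so
$$
\partial_\varepsilon R_\Omega(\omega)=-\omega^2R_\Omega(\omega)VR_\Omega(\omega).
$$
Since $(\omega-\omega_j(\varepsilon))^nR_\Omega(\omega)$ is holomorphic in
$\omega$ and smooth in $\varepsilon$, the left-hand side has a pole of
order at most $n+1<2n$. Hence $AVA=0$ for all $V$.

We have $P(\omega_j)A=0$ and $AP(\omega_j)=0$ on $C_0^\infty(\Omega)$. So
the kernel $A(x,x')$ solves a second order elliptic equation with real
principal part in each variable, and is smooth. We have shown that
$$
A(x,y)A(y,x')=0,\quad x,x'\in\Omega,\ y\in\Omega_0.
$$
Choose $x,x'$ with $A(x,x')\neq0$. By unique continuation on the connected
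set $\Omega$, each of the functions $A(x,\cdot)$ and $A(\cdot,x')$ is
nonzero on an open dense set. This is a contradiction.
\end{proof}

\end{document}
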